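\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\huge On Strong Solutions of L\'evy Noise Driven SDE's with Drifts of Finite Energy}

\bigskip\bigskip

{\Large Abstract}
\end{center}

We prove that finite energy solutions of an SDE with additive L\'evy noise are strong and pathwise unique. The L\'evy process, the dimension and the initial law are arbitrary. The energy measures the gradient of the drift along the path, in the norm dual to the Dirichlet form of the noise. The proof rests on the entropy production of the two-point motion and uses neither a Zvonkin transformation nor Girsanov's theorem. As a consequence we obtain a DiPerna--Lions theory in which the jumps lower the required regularity. For $\alpha$-stable noise, divergence free drifts in $L^2_tH^{1-\alpha/2}_x$ generate unique strong flows in every dimension, and the exponent is optimal for $d\ge2$. For all $\alpha\in(1,2)$ we also construct unique strong solutions from every point when the drift jumps across Lipschitz hypersurfaces.

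\section{Introduction}

The subject of this paper is the stochastic differential equation (SDE)
\begin{equation}
X_t=X_0+\int_0^tb(s,X_s)\,ds+L_t,\qquad 0\le t\le T,  \label{SDE}
\end{equation}
with a Borel drift $b:[0,T]\times\R^d\to\R^d$ and a L\'evy process $L$ in $\R^d$. We ask when a solution is \emph{strong}, that is, determined by $X_0$ and $L$, although $b$ is far from being Lipschitz continuous.

For Brownian noise this is the case for all bounded drifts \cite{Zvonkin,Veretennikov} and for drifts satisfying subcritical or certain critical integrability conditions \cite{KR,RZ}. Counterexamples just beyond these classes were found recently in \cite{HR,LZ}.

Jump noise is less regularizing. For $\alpha$-stable $L$, uniqueness may fail if $b$ is H\"older continuous of order $\beta<1-\alpha$ \cite{TTW}. Priola \cite{Priola} proved strong well-posedness for $\beta>1-\alpha/2$ and $\alpha\ge1$, and the restriction on $\alpha$ was removed in \cite{CSZ,CZZ}. Haadem and Proske \cite{HP}, whose work is our starting point, constructed strong solutions by Malliavin calculus for truncated stable noise and $\alpha+\beta>2$. Zhang \cite{Zhang} treated $\alpha>1$ and bounded drifts in $W^{\beta,p}$ with $\beta>1-\alpha/2$ and $p>2d/\alpha$, which allows jump discontinuities if $\alpha>2d/(d+1)$. See also \cite{SX,TW}. The multidimensional results in these papers rest on a Kolmogorov equation whose solution must have a bounded gradient. This requires non-degenerate noise and a drift which is subcritical for the scaling of the equation.

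A different line of work goes back to DiPerna and Lions \cite{DL} and Crippa and De Lellis \cite{CDL}; see \cite{ZhangJ} for equations with jumps. It needs no non-degeneracy, but it asks for a full derivative of $b$. Closest in spirit to our result is the criterion of Champagnat and Jabin \cite{CJ} for Brownian equations, in which a maximal function of $\nabla b$ is integrated against the law of the solution.

In this paper we prove one criterion which combines the gain of regularity of the first approach with the generality of the second. Let $\cS$ be the symmetric part of the generator of $L$, without the large jumps, and let $\Gamma$ be its carr\'e du champ. Write
\begin{equation}
\nabla b=A+\cS V  \label{split}
\end{equation}
with matrix fields $A$ and $V$, and let $M$ be the Hardy--Littlewood maximal operator. Our main result (Theorem \ref{Main}) says the following. \emph{For every L\'evy process and every initial law, solutions which run through Lebesgue points of $b$ and satisfy}
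\begin{equation}
\int_0^T\Big(M|b|+M|A|+\big(M\sqrt{\Gamma(V)}\big)^2\Big)(t,X_t)\,dt<\infty\quad\text{a.s.}  \label{energy}
\end{equation}
\emph{are strong and pathwise unique.} For $\alpha$-stable noise $\sqrt{\Gamma(V)}$ is a square function measuring $1-\alpha/2$ derivatives of $b$. So Priola's amount of regularity is needed only along the path, and only in a square integrable sense. Nothing is assumed about continuity, boundedness, scaling or the divergence of $b$, and the solution need not have densities. We draw the following conclusions, which to our knowledge are new.

\begin{enumerate}
\item Let $\Psi$ be the characteristic exponent of an arbitrary L\'evy process. A drift $b\in L^2_{t,x}$ with divergence bounded from below and
\[
\int_0^T\!\!\int\frac{|\xi|^2\,|\hat b(t,\xi)|^2}{1+\operatorname{Re}\Psi(\xi)}\,d\xi\,dt<\infty
\]
generates a unique almost everywhere flow of strong solutions (Theorem \ref{Flow}).

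\item If $\operatorname{Re}\Psi(\xi)\ge c|\xi|^\alpha$ at infinity, the same holds for $b\in L^p_tW^{s,p}_x$ with $1<p\le2$ and $s=1-\alpha+\alpha/p$ (Corollary \ref{Sobolev}). This line does not depend on the dimension. It joins the exponent $1$ of DiPerna and Lions to the exponent $1-\alpha/2$ of Priola, and for $d\ge 2$ it is optimal at each of its points (Theorem \ref{Sharp}).

\item For stable or truncated stable noise with any $\alpha\in(1,2)$, piecewise H\"older drifts with jumps across Lipschitz hypersurfaces have unique strong solutions from every point. Bounded drifts of bounded variation have them outside a set of starting points of dimension at most $d-\alpha$ (Theorem \ref{Jump}).
\end{enumerate}

Let us explain the method. Given two solutions $X,X'$, we estimate $E\log(1+|X_t-X_t'|^2/\eps^2)$, as in \cite{CDL}. The term $\cS V$ in \eqref{split} is integrated by parts against the joint law of $(X_t,X'_t)$, smoothed at scale $\eps$. This costs the square root of the Fisher information of that law in the direction of the common noise. The Fisher information is in turn controlled by the production of entropy, and at resolution $\eps$ only $O(\log(1/\eps))$ entropy is available. The entropy produced by the drift is absorbed by the same integration by parts. The logarithmic functional is therefore $O(\sqrt{\log(1/\eps)})$, which forces $X=X'$. Dual Dirichlet norms were used to control additive functionals by Kipnis and Varadhan \cite{KV}. For smooth diffusions, a relation between Lyapunov exponents and Fisher information is due to Bedrossian, Blumenthal and Punshon-Smith \cite{BBP}, and it is used in \cite{LZ} to disprove strong existence. In contrast to \cite{HP}, we make no claim on Malliavin differentiability.

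Section 2 fixes the notation and defines the energy. Section 3 contains the estimates in terms of Fisher information and a compactness lemma. In Section 4 we prove the main result, construct strong solutions and show that the exponents are sharp.

\section{Framework}

\subsection{L\'evy Processes}

Let $L$ have Gaussian covariance $Q$, L\'evy measure $\nu$ and exponent $\Psi$, so that $Ee^{i\xi\cdot L_t}=e^{-t\Psi(\xi)}$. Let $\sigma_1,\dots,\sigma_d$ be the columns of $Q^{1/2}$ and let $\mu(dy)=\frac12\one_{\{|y|\le1\}}(\nu(dy)+\nu(-dy))$. Define
\begin{align}
\cS\varphi(x)&=\tfrac12\sum_i\partial_{\sigma_i}^2\varphi(x)+\tfrac12\int\big(\varphi(x+y)+\varphi(x-y)-2\varphi(x)\big)\mu(dy),\label{S}\\
\Gamma(\varphi)(x)&=\sum_i|\partial_{\sigma_i}\varphi(x)|^2+\int|\varphi(x+y)-\varphi(x)|^2\mu(dy).\label{Gamma}
\end{align}
The operator $\cS$ preserves $C_c^\infty$ and hence acts on distributions. The symbol $\psi$ of $-\cS$ satisfies $\psi\le\operatorname{Re}\Psi\le\psi+2\nu(|y|>1)$. Moreover $\int\Gamma(\varphi)\,dx=2(2\pi)^{-d}\int\psi|\hat\varphi|^2d\xi$, and Minkowski's inequality gives $\Gamma(\zeta*\varphi)^{1/2}\le|\zeta|*\Gamma(\varphi)^{1/2}$.

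We call $L$ \emph{$\alpha$-stable} if it is symmetric with $Q=0$ and $\nu(dy)=|y|^{-d-\alpha}dy$, and \emph{truncated $\alpha$-stable} if this measure is restricted to $|y|\le1$.

A \emph{solution} of \eqref{SDE} is an adapted c\`adl\`ag process $X$, on a filtered probability space on which $L$ is a L\'evy process with respect to the filtration, such that a.s.\ the integral converges absolutely and \eqref{SDE} holds. It is \emph{strong} if it is adapted to the completed filtration generated by $X_0$ and $L$. It has \emph{bounded densities} if $P(X_t\in dx)\le C\,dx$ for some $C$ and all $t\le T$.

\subsection{Maximal Functions and Fractional Sobolev Spaces}

For $h\ge0$ let $[h]_{x,r}$ be the mean of $h$ over the ball $B(x,r)$, and put
\[
Mh(x)=\sup_{r>0}\,[h]_{x,r},\qquad \widetilde M_\eps h(x)=\sup_{r>0}\min\{1,\sqrt{r/\eps}\}\,[h]_{x,r}\le Mh(x).
\]
These operators always act in the space variable. We write $L^p(E)$ for $L^p(0,T;E)$. Let $\Delta_k$, $k\ge0$, be the inhomogeneous Littlewood--Paley blocks. For $0<s<1$ the Sobolev--Slobodeckij space $W^{s,p}(\R^d)$ has the equivalent norm $(\sum_k2^{ksp}\|\Delta_kh\|_p^p)^{1/p}$, see \cite{Triebel}, and $H^s=W^{s,2}$. Finally, $H^{-\Psi}$ is the space of tempered distributions with $\int|\hat h|^2(1+\operatorname{Re}\Psi)^{-1}d\xi<\infty$.

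\subsection{Solutions of Finite Energy}

\begin{definition}
A \emph{gauge} for $b$ is a pair of Borel functions $H,G:[0,T]\times\R^d\to[0,\infty]$ with the following property. For a.e.\ $t$ the field $b(t,\cdot)$ is locally integrable and $\nabla b(t,\cdot)=A+\cS V$ in the sense of distributions, where $A$ and $\partial_{\sigma_i}V$ are locally integrable, $(1+|x|)^{-k}V$ is integrable for some $k$, and
\[
|A|\le H(t,\cdot),\qquad\Gamma(V)\le G(t,\cdot)^2\qquad\text{a.e.}
\]
\end{definition}

\begin{definition}
A solution $X$ has \emph{finite energy} with respect to the gauge $(H,G)$ if
\begin{enumerate}
\item[(E1)] a.s., for a.e.\ $t$, $X_t$ is a Lebesgue point of $b(t,\cdot)$, i.e.\ $[\,|b(t,\cdot)-b(t,X_t)|\,]_{X_t,r}\to0$ as $r\to0$;
\item[(E2)] $\int_0^T\big(M|b|+(MG)^2\big)(t,X_t)\,dt<\infty$ a.s.;
\item[(E3)] $\frac1{\log(1/\eps)}\int_0^T\widetilde M_\eps H(t,X_t)\,dt\to0$ in probability as $\eps\to0$.
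\end{enumerate}
\end{definition}

Condition (E1) holds if $b$ is continuous in $x$, or if $X_t$ has a density for a.e.\ $t$. Condition (E3) holds if $\int_0^TMH(t,X_t)dt<\infty$ a.s., as in \eqref{energy}. The weaker form is needed for merely integrable $H$. All three conditions depend only on the law of $X$.

\section{Preliminary Results}

In Sections 3.1 and 3.2 we work on $\R^{2d}$, with points $w=(x,x')$. Put $\bar y=(y,y)$ and $\delta_y\varphi(w)=\varphi(w+\bar y)-\varphi(w)$. For functions on $\R^{2d}$ we define $\cS$ and $\Gamma$ by \eqref{S} and \eqref{Gamma} with $\bar y,\bar\sigma_i$ in place of $y,\sigma_i$. In these two subsections $C$ depends only on $d$.

\subsection{Fisher Information at Finite Resolution}

Let $K(w)=c\,(1+|w|^2)^{-N/2}$, $N=4d+3$, be a probability density on $\R^{2d}$. Then
\[
|\nabla^mK|\le C_mK,\qquad K*K\le CK,\qquad\int|w|^{2d+2}K(w)\,dw<\infty .
\]
For a number $q\in(0,\frac12)$, to be fixed in the next lemma, put $\eps_k=q^k$ and $K_k=\eps_k^{-2d}K(\cdot/\eps_k)$. A finite function $W\ge0$ is called \emph{$l$-slow} if $W(w+h)\le(1+|h|/\eps_l)^dW(w)$ for all $w,h$. The following expansion is a variant of a device of Fefferman and Stein \cite{FS}.

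\begin{lemma}\label{Deconv}
There is $q=q(d)$ with the following property. Let $W$ be $K_l$ or an $l$-slow function. Let $\varphi$ be a $C^2$ function with values in a Hilbert space such that $\eps_l^m|\nabla^m\varphi|\le W$ for $m\le2$. Define $\varphi_l=\varphi$ and $\varphi_{k+1}=\varphi_k-K_k*\varphi_k$. Then $K_k*W\le CW$ for $k\ge l$, and
\[
\varphi=\sum_{k\ge l}K_k*\varphi_k,\qquad|\varphi_k|\le Cq^{3(k-l)/2}\,W .
\]
\end{lemma}

\begin{proof}
The constants $C_1,C_2,C_3$ below do not depend on $q$. In both cases $K_l*W\le C_1W$, and $W(w+h)\le C_1W(w)$ for $|h|\le\eps_l$. For $k\ge l$ and $|h|>\eps_l$ we have $K_k(h)\le C_1q^{2(k-l)}K_l(h)$. Hence $K_k*W\le C_2W$, and by induction
\[
\eps_l^m|\nabla^m\varphi_k|\le(1+C_2)^{k-l}W,\qquad m\le2 .
\]
In $\varphi_{k+1}(w)=\int K_k(h)(\varphi_k(w)-\varphi_k(w+h))dh$ we use Taylor's formula and the symmetry of $K_k$ for $|h|\le\eps_l$, and the above bound on $K_k$ for $|h|>\eps_l$. This gives $|\varphi_{k+1}|\le C_3q^{2(k-l)}(1+C_2)^{k-l}W$. Choose $q$ with $(1+C_2)\sqrt q\le1$. The series telescopes.
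\end{proof}

Let $f$ be a nonzero positive measure on $\R^{2d}$ with mass at most one and with moments of all orders. Define
\[
\rho_k=K_k*f,\qquad S_k=\eps_k\nabla\log\rho_k,\qquad I_k=\int\Gamma(\sqrt{\rho_k})\,dw,\qquad J_l=\sum_{k\ge l}q^{3(k-l)/2}I_k^{1/2}.
\]
Thus $I_k$ is the Fisher information of $f$ at resolution $\eps_k$ in the direction of the noise. Since $\eps_k^m|\nabla^m\rho_k|\le C_m\rho_k$, we have $\eps_k^m|\nabla^mS_k|\le C$ for $m\le2$. For the same reason, with $C_L$ depending also on $Q$ and $\mu$,
\begin{equation}
I_k\le C_L\eps_k^{-2},\qquad J_l\le C_L\eps_l^{-1}.\label{apriori}
\end{equation}

\begin{lemma}\label{Score}
We have $\int\rho_l\,\Gamma(S_l)\,dw\le CJ_l^2$.
\end{lemma}

\begin{proof}
Fix $h\in\R^{2d}$ and let a prime denote translation by $h$. Then
\[
\rho_l\,(S_l'-S_l)=\eps_l\nabla(\rho_l'-\rho_l)-S_l'\,(\rho_l'-\rho_l),
\]
and the same identity holds with primed and unprimed quantities exchanged. Expand the kernels $K_l$ and $\eps_l\nabla K_l$ by Lemma \ref{Deconv}. As $S_l$ is bounded, we obtain
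\[
(\rho_l+\rho_l')\,|S_l'-S_l|\le C\sum_{k\ge l}q^{3(k-l)/2}K_l*|\rho_k'-\rho_k| .
\]
By the Cauchy--Schwarz inequality and $K_l*K_k\le CK_l$,
\[
\big(K_l*|\rho_k'-\rho_k|\big)^2\le C(\rho_l+\rho_l')\;K_l*\big(\sqrt{\rho_k'}-\sqrt{\rho_k}\big)^2 .
\]
Therefore
\[
\|S_l'-S_l\|_{L^2(\rho_l)}\le C\sum_{k\ge l}q^{3(k-l)/2}\big\|\sqrt{\rho_k'}-\sqrt{\rho_k}\big\|_{L^2(dw)} .
\]
For the jump part of $\Gamma$ put $h=\bar y$ and take the norm in $L^2(\mu)$. For the Gaussian part put $h=\delta\bar\sigma_i$. The right hand side is then at most $C\delta J_l$, and we divide by $\delta$ and let $\delta\to0$.
\end{proof}

The next lemma is an integration by parts against the possibly singular measure $f$. We say that $v$ is \emph{$l$-controlled by $W$} if $v$ is smooth, $v$ and its derivatives grow at most polynomially, and $\eps_l^m\Gamma(\nabla^mv)^{1/2}\le W$ for $m\le2$.

\begin{lemma}\label{Dual}
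Let $v$ be $l$-controlled by an $l$-slow function $W$, and let $\Theta$ be smooth with $\eps_l^m|\nabla^m\Theta|\le1$ for $m\le2$. Then
\[
\Big|\int\Theta\,\cS v\,df\Big|\le C\|W\|_{L^2(f)}\Big(J_l+\|\Gamma(\Theta)^{1/2}\|_{L^2(f)}\Big).
\]
\end{lemma}

\begin{proof}
Assume first that $Q=0$ and that $\mu$ is a finite symmetric measure on the unit ball. Put $\varphi(w,y)=\frac12(\Theta(w)+\Theta(w+\bar y))\,\delta_yv(w)$. Then
\[
\Theta\,\cS v=\int\varphi(\cdot,y)\,\mu(dy)-\frac12\int\delta_y\Theta\;\delta_yv\;\mu(dy).
\]
The last term is bounded by $W\,\Gamma(\Theta)^{1/2}$. The $L^2(\mu)$-valued function $w\mapsto\varphi(w,\cdot)$ satisfies the assumption of Lemma \ref{Deconv}, up to a constant factor. It changes sign under the involution $(w,y)\mapsto(w+\bar y,-y)$, which preserves $dw\,\mu(dy)$, and so do the functions $\varphi_k$. Hence
\[
\iint\varphi\,d\mu\,df=\sum_{k\ge l}\iint\varphi_k\,\rho_k\,d\mu\,dw=-\frac12\sum_{k\ge l}\iint\varphi_k\,\delta_y\rho_k\,d\mu\,dw .
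\]
Write $\delta_y\rho_k=(\sqrt{\rho_k}+\sqrt{\rho_k}(\cdot+\bar y))\,\delta_y\sqrt{\rho_k}$. By the Cauchy--Schwarz inequality and the same involution, the $k$-th term is at most
\[
\Big(\iint\varphi_k^2\rho_k\,d\mu\,dw\Big)^{1/2}I_k^{1/2}\le Cq^{3(k-l)/2}\Big(\int K_k*W^2\,df\Big)^{1/2}I_k^{1/2}.
\]
Since $W$ is $l$-slow, $K_k*W^2\le CW^2$. This proves the claim in the special case.

In general we apply the special case to $\mu_\delta$, the sum of $\one_{\{|y|>\delta\}}\mu$ and of atoms of mass $1/(2\delta^2)$ at the points $\pm\delta\sigma_i$. For small $\delta$ the function $v$ is $l$-controlled by $CW$ with respect to $\mu_\delta$, because $W$ is $l$-slow. The quantities $I_k$ formed with $\mu_\delta$ do not exceed the original ones. As $\delta\to0$, the expressions $\cS v$ and $\Gamma(\Theta)$ formed with $\mu_\delta$ converge pointwise to the original ones, with polynomial bounds. Dominated convergence ends the proof.
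\end{proof}

\subsection{Estimates of the Drift Terms}

We fix a time $t$ at which the decomposition in the definition of the gauge $(H,G)$ holds, and drop $t$ from the notation. Let $\eta\in C_c^\infty(B(0,1))$ be a fixed probability density on $\R^d$, and let $\eta_\eps=\eps^{-d}\eta(\cdot/\eps)$. Put
\[
b_l=b*\eta_{\eps_l},\qquad B(w)=(b(x),b(x')),\qquad B_l(w)=(b_l(x),b_l(x')).
\]
Let $H_l(w)=\sup_{r\ge\eps_l}[H]_{x,r}+\sup_{r\ge\eps_l}[H]_{x',r}$, and define $G_l$ in the same way. Set
\[
h_l=\int H_l\,df,\qquad g^2=\int\big(MG(x)+MG(x')\big)^2df,\qquad R_l=h_l+gJ_l .
\]
We assume that these numbers are finite and that $M|b|$ is finite somewhere. Then $H_l$ and $G_l$ are $l$-slow, and $b_l$ and $\nabla b_l$ are $O(|x|^d)$ at infinity. The two test functions of interest are
\[
\Phi_k=K_k*\log\rho_k,\qquad F_k(w)=\log\big(1+|x-x'|^2/\eps_k^2\big).
\]

\begin{lemma}\label{Drift}
For $m\ge k$,
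\[
\Big|\int B_m\cdot\nabla\Phi_k\,df\Big|+\Big|\int B_m\cdot\nabla F_k\,df\Big|\le C\sum_{l=k}^mq^{l-k}R_l .
\]
\end{lemma}

\begin{proof}
Say that a function $Y$ is \emph{of type $(l,\lambda)$} if $Y=a+\cS v$, where $|a|\le\lambda H_l$ and $v$ is $l$-controlled by $\lambda G_l$. For such $Y$, and for $\Theta$ as in Lemma \ref{Dual} up to a constant factor,
\begin{equation}
\Big|\int\Theta\,Y\,df\Big|\le C\lambda\Big(R_l+g\,\|\Gamma(\Theta)^{1/2}\|_{L^2(f)}\Big).\label{type}
\end{equation}
If $\zeta\in C_c^\infty(B(0,1))$, then $\zeta_\eps*\nabla b=\zeta_\eps*A+\cS(\zeta_\eps*V)$ and
\begin{equation}
|\zeta_\eps*A|(x)\le C_\zeta[H]_{x,\eps},\qquad\eps^n\,\Gamma\big(\nabla^n(\zeta_\eps*V)\big)^{1/2}(x)\le C_\zeta[G]_{x,\eps},\quad n\le2.\label{moll}
\end{equation}
We write $B_m=B_k+\sum_{l=k}^{m-1}(B_{l+1}-B_l)$ and proceed in three steps.

\textbf{(A)} \emph{The small scales.} The function $\eta_q-\eta$ has integral zero, so it is the divergence of a field in $C_c^\infty(B(0,1))$. By \eqref{moll}, $B_{l+1}-B_l$ is therefore of type $(l,C\eps_l)$. For $l\ge k$ we may use \eqref{type} with $\Theta=\eps_k\nabla F_k$ and with $\Theta=\eps_k\nabla\Phi_k=K_k*S_k$. In the first case $\Gamma(\Theta)=0$. In the second case $\int\Gamma(\Theta)df\le\int\rho_k\Gamma(S_k)dw\le CJ_k^2$ by Lemma \ref{Score}. So $B_{l+1}-B_l$ contributes at most $Cq^{l-k}(R_l+R_k)$.

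\textbf{(B)} \emph{The term $B_k\cdot\nabla\Phi_k$.} In
\[
\int B_k\cdot\nabla\Phi_k\,df=\iint K_k(h)\,B_k(w)\cdot\nabla\log\rho_k(w+h)\,dh\,f(dw)
\]
we insert $B_k(w)=B_k(w+h)-\int_0^1\nabla B_k(w+\theta h)h\,d\theta$. The first summand gives $\int B_k\cdot\nabla\rho_k=-\int\rho_k\dv B_k$; there are no boundary terms since $\rho_k(w)=O(|w|^{-N})$. Thus the integral equals
\[
-\int K_k(h)\bigg[\int\dv B_k(w+h)\,f(dw)+\int_0^1\!\!\int S_k(w+h)\cdot\nabla B_k(w+\theta h)\frac h{\eps_k}\,f(dw)\,d\theta\bigg]dh .
\]
By \eqref{moll}, $\nabla B_k(\cdot+\theta h)$ is of type $(k,C(1+|h|/\eps_k)^d)$. By \eqref{type}, with $\Theta=1$ and $\Theta=S_k(\cdot+h)$, the bracket is bounded by
\[
C(1+|h|/\eps_k)^{d+1}\bigg(R_k+g\Big(\int\Gamma(S_k)(w+h)\,f(dw)\Big)^{1/2}\bigg).
\]
We integrate against $K_k(h)dh$. The Cauchy--Schwarz inequality, the moment bound for $K$ and Lemma \ref{Score} give the bound $CR_k$.

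\textbf{(C)} \emph{The term $B_k\cdot\nabla F_k$.} Let $z=x-x'$ and $\ell=(\eps_k^2+|z|^2)^{1/2}$. For $|u|\le1$ we join $x'$ to $x$ by the curve $\gamma=x'+\theta z+\theta(1-\theta)\ell u$, $0\le\theta\le1$. Then
\[
B_k\cdot\nabla F_k(w)=\frac{2z}{\ell^2}\cdot\big(b_k(x)-b_k(x')\big)=\int_0^1\!\!\int\Pi:\nabla b_k(\gamma)\,\eta(u)\,du\,d\theta,
\]
where $\Pi=2\ell^{-2}z\otimes(z+(1-2\theta)\ell u)$. As functions of $w$, both $\Pi$ and $\nabla\gamma$ depend only on $z$, and their derivatives of order $n\le2$ are bounded by $C\eps_k^{-n}$. Moreover $\gamma(w+\bar y)=\gamma(w)+y$. Hence $B_k\cdot\nabla F_k=a+\cS v$, where $a$ and $v$ are given by the same integral with $\nabla b_k$ replaced by $\eta_{\eps_k}*A$ and $\eta_{\eps_k}*V$, respectively. By \eqref{moll},
\[
\eps_k^n\,\Gamma(\nabla^nv)^{1/2}(w)\le C\int_0^1\!\!\int[G]_{\gamma,\eps_k}\,\eta(u)\,du\,d\theta,\qquad n\le2 .
\]
For $\theta\le\frac12$ the inner integral is the integral of $G$ against a probability density which is supported in $B(x',2\theta\ell+\eps_k)$ and bounded by $C(\theta\ell+\eps_k)^{-d}$. So it is at most $CG_k(w)$. For $\theta\ge\frac12$ we argue in the same way with a ball around $x$. Likewise $|a|\le CH_k$. Thus $B_k\cdot\nabla F_k$ is of type $(k,C)$, and \eqref{type} with $\Theta=1$ gives the bound $CR_k$.
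\end{proof}

\subsection{A Compactness Lemma}

The following standard fact is needed only for the constructions in Sections 4.2 and 4.4.

\begin{lemma}\label{Compact}
For $i=1,2$ and $m\ge1$ let $X^{i,m}$ solve \eqref{SDE} with a drift $b^{i,m}$, all on the same filtered space and with the same $L$. Suppose that $b^{i,m}\to b$ in $L^1_{loc}([0,T]\times\R^d)$, that $X_0^{i,m}\to X_0$ a.s., that the densities of $X^{i,m}_t$ are bounded by one constant $C_0$, and that the functions $b^{i,m}(t,X^{i,m}_t)$ are uniformly integrable on $[0,T]\times\Omega$. Then the laws of $(X^{1,m}-L,X^{2,m}-L,L)$ are tight in $C\times C\times D$. Every limit point defines two solutions with drift $b$, with the same noise and initial value, and with densities bounded by $C_0$.
\end{lemma}

\begin{proof}
Uniform integrability makes the drift integrals equicontinuous in probability, which gives tightness. Since $L$ has no fixed discontinuities, the density bound and the independence of the increments of $L$ from the joint past pass to the limit. For a vector field $c$ put
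\[
\mathcal D_c(X,L)=1\wedge\sup_t\Big|X_t-X_0-L_t-\int_0^tc(s,X_s)ds\Big|.
\]
If $c$ is bounded and continuous, then $\mathcal D_c$ is continuous, and
\[
E\mathcal D_c(X^{i,m},L)\le P(\sup_t|X_t^{i,m}|\ge R)+C_0\|b^{i,m}-c\|_{L^1([0,T]\times B(0,R))}.
\]
For a limit process, $E|\mathcal D_b-\mathcal D_c|$ obeys the same bound with $b$ in place of $b^{i,m}$. Letting $m\to\infty$, then $c\to b$, and then $R\to\infty$, we get $\mathcal D_b=0$ a.s.
\end{proof}

\section{Construction of Strong Solutions via Entropy Production}

\subsection{The Main Result}

\begin{theorem}\label{Main}
Let $L$ be any L\'evy process in $\R^d$, $d\ge1$, and let $b$ be a Borel drift with a gauge $(H,G)$. Two finite energy solutions of \eqref{SDE} on the same filtered space, with the same $L$ and the same $X_0$, are indistinguishable. Every finite energy solution is strong, and its law is determined by the law of $X_0$.
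\end{theorem}

\begin{proof}
Let $X,X'$ be two such solutions and let $U=(X,X')$.

\textbf{1.} \emph{Localization.} We condition on the event that $|X_0|\le n$ and that $L$ has no jump larger than $n$ in $[0,T]$, where $n\ge1$. Under the conditioned measure $L$ is a L\'evy process for the same filtration, with the same $Q$ and $\mu$, and (E1)--(E3) remain true. These events exhaust $\Omega$. So we may assume that $X_0$ and the jumps of $L$ are bounded. Put
\begin{align*}
e_t&=\big(M|b|+(MG)^2\big)(t,X_t)+\big(M|b|+(MG)^2\big)(t,X'_t),\\
e^j_t&=\widetilde M_{\eps_j}H(t,X_t)+\widetilde M_{\eps_j}H(t,X'_t).
\end{align*}
Any two of the processes $e^j$ are comparable, so by (E3) each of them is a.s.\ integrable in time. Fix $\kappa\in(0,\frac18)$. By (E2) and (E3) there is $R$ such that for all large $j$ the event
\[
\Omega_j=\Big\{\int_0^Te_t\,dt\le\kappa R,\quad\int_0^Te^j_t\,dt\le\kappa^2j\Big\}
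\]
has probability at least $1-2\kappa$. For such $j$ define
\[
c_t=\frac{e_t}R+\frac{e_t^j}{\kappa j},\qquad\pi_t=\Big(1-\int_0^tc_s\,ds\Big)^+,\qquad f_t(\varphi)=E[\pi_t\,\varphi(U_t)].
\]
We use the notation of Section 3 for $f=f_t$. In what follows $C$ depends only on $d$, while $C'$ may depend on everything except $t$ and the indices $j,k,l,m$.

On $\Omega_j$ we have $\pi_T\ge\frac34$, so $f_t$ has mass at least $\frac12$. On $\{\pi_t>0\}$ we have $|U_t|\le\xi:=2(|X_0|+R+\sup_s|L_s|)$, and $\xi$ has moments of all orders. From $\int_0^Tc_t\one_{\{\pi_t>0\}}dt\le1$ we obtain
\begin{equation}
\int_0^Tg^2\,dt\le2R,\qquad\int_0^Th_l\,dt\le q^{-(l-j)/2}\kappa j\quad\text{for }l\ge j.\label{budget}
\end{equation}
In particular Lemma \ref{Drift} applies for a.e.\ $t$. By (E1) and dominated convergence,
\begin{equation}
r_m:=\int_0^Tf_t(|B-B_m|)\,dt\le CR,\qquad r_m\to0\quad\text{as }m\to\infty .\label{rm}
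\end{equation}
Let $\cL$ be the generator of the L\'evy process $(L,L)$. By It\^o's formula, for $\varphi\in C^2$ with bounded first and second derivatives, $f_t(\varphi)$ is absolutely continuous and
\begin{equation}
\frac d{dt}f_t(\varphi)=f_t(B\cdot\nabla\varphi+\cL\varphi)-E\big[c_t\one_{\{\pi_t>0\}}\varphi(U_t)\big].\label{Ito}
\end{equation}

\textbf{2.} \emph{The entropy balance.} There is a ball, independent of $t$ and $j$, which has $f_t$-measure at least $\frac14$. Because of the polynomial tail of $K$ this gives, for $k\ge1$,
\begin{equation}
|\log\rho_k(w)|+|\Phi_k(w)|\le C'\big(k+\log(1+|w|)\big).\label{logbound}
\end{equation}
In particular $|\int\rho_k\log\rho_k\,dw|\le C'k$. We apply \eqref{Ito} to $\varphi=K_k(w-\cdot)$, multiply by $1+\log\rho_k(w)$ and integrate in $w$ and $t$. Fubini's theorem applies by \eqref{logbound}, since $|\nabla K_k|$ and $|\cL K_k|$ are bounded by multiples of $K_k$. We get
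\[
\Big[\int\rho_k\log\rho_k\,dw\Big]_{t=0}^{t=T}=\int_0^Tf_t(B\cdot\nabla\Phi_k+\cL\Phi_k)\,dt-E\int_0^Tc_t\one_{\{\pi_t>0\}}\big(1+\Phi_k(U_t)\big)dt .
\]
The last term is at most $C'(k+E\log(1+\xi))$ in absolute value. Next, $f_t(\cL\Phi_k)=\int\rho_k\,\cL\log\rho_k\,dw$. Here the first order terms vanish, since $\int\nabla\rho_k=0$. Further,
\[
\int\rho_k\,\partial^2_{\bar\sigma_i}\log\rho_k=-4\int|\partial_{\bar\sigma_i}\sqrt{\rho_k}|^2,\qquad
\int\rho_k\,\delta_y\log\rho_k\le-\int(\delta_y\sqrt{\rho_k})^2,
\]
where we used $\log a\le2(\sqrt a-1)$. The last integral is even in $y$. Hence $f_t(\cL\Phi_k)\le-I_k$, and
\begin{equation}
i_k:=\int_0^TI_k\,dt\le C'k+\Big|\int_0^Tf_t(B\cdot\nabla\Phi_k)\,dt\Big|.\label{balance}
\end{equation}

\textbf{3.} \emph{The Fisher information grows logarithmically.} We have $|\nabla\Phi_k|\le C\eps_k^{-1}$. So \eqref{balance}, Lemma \ref{Drift} and \eqref{budget} give, for $j\le k\le m$,
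\begin{equation}
i_k\le C'\bigg(k+\frac{r_m}{\eps_k}+\sum_{l=k}^mq^{l-k}\Big(q^{-(l-j)/2}j+\|J_l\|_{L^2(0,T)}\Big)\bigg).\label{hier}
\end{equation}
First take $m=k$. By \eqref{apriori} and \eqref{rm} we find $i_k=O(q^{-k})$ as $k\to\infty$. Consequently
\[
\Lambda:=\sup_{k\ge j}q^{k-j}\,i_k<\infty .
\]
By the definition of $J_l$,
\begin{equation}
\|J_l\|_{L^2(0,T)}\le Cq^{-(l-j)/2}\sqrt\Lambda,\qquad l\ge j.\label{Jl}
\end{equation}
Now let $m\to\infty$ in \eqref{hier}. We obtain $i_k\le C'k+C'q^{-(k-j)/2}(j+\sqrt\Lambda)$. Multiplying by $q^{k-j}$ and taking the supremum gives $\Lambda\le C'(j+\sqrt\Lambda)$, that is,
\begin{equation}
\Lambda\le C'j.\label{Lambda}
\end{equation}

\textbf{4.} \emph{Pathwise uniqueness.} Apply \eqref{Ito} to $F_j$. We have $F_j\ge0$, $\cL F_j=0$ and $f_0(F_j)=0$. By \eqref{rm}, Lemma \ref{Drift}, \eqref{budget}, \eqref{Jl} and \eqref{Lambda},
\[
f_t(F_j)\le C\sum_{l\ge j}q^{l-j}\int_0^TR_l\,ds\le C\kappa j+C'\sqrt j .
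\]
On the other hand, for $\delta>0$,
\[
f_t(F_j)\ge\tfrac34\log\big(1+\delta^2q^{-2j}\big)\,\big(P(|X_t-X_t'|>\delta)-2\kappa\big).
\]
Dividing by $j$ and letting $j\to\infty$ we get $P(|X_t-X'_t|>\delta)\le C\kappa$. Since $\kappa$, $\delta$ and $t$ are arbitrary and $X-X'$ is continuous, $X=X'$.

\textbf{5.} \emph{Strong solutions.} This is the argument of Yamada and Watanabe \cite{YW}. Given two finite energy solutions with the same initial law, realize them with a common pair $(X_0,L)$ and conditionally independent given this pair. The conditional law of each of them up to time $t$ depends only on $X_0$ and $L|_{[0,t]}$. Hence $L$ is a L\'evy process for the joint filtration. Both solutions still have finite energy, so they coincide. This proves uniqueness in law. Applied to two copies of one solution, it shows that the conditional law of $X_t$ given $X_0$ and $L|_{[0,t]}$ is a point mass.
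\end{proof}

\begin{corollary}\label{Bounded}
Let $b$ be bounded and continuous in $x$, with a gauge $H\in L^1(L^\infty)$, $G\in L^2(L^\infty)$. Then \eqref{SDE} has a pathwise unique strong solution from every point. For every L\'evy process this applies to $b(x)=\int e^{i\xi\cdot x}m(d\xi)$, if $m$ is a finite vector measure with $\int|\xi|\,(1+\operatorname{Re}\Psi(\xi))^{-1/2}|m|(d\xi)<\infty$.
\end{corollary}

\begin{proof}
A solution exists by mollification and tightness, and every solution has finite energy. In the example take $V=-(1-\cS)^{-1}\nabla b$ and $A=-V$, and use $\Gamma(e^{i\xi\cdot x})=2\psi(\xi)$.
\end{proof}

\subsection{Flows with Drifts of Fractional Sobolev Regularity}

\begin{theorem}\label{Flow}
Let $L$ be any L\'evy process. Assume that $b\in L^1(L^r)+L^1(L^\infty)$ for some $r\in(1,\infty)$ and that
\begin{equation}
\nabla b\in L^1(L^1)+L^1(L^\infty)+L^2(H^{-\Psi}).\label{class}
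\end{equation}
\begin{enumerate}
\item[(i)] Solutions with bounded densities are strong, and they are pathwise unique in this class.
\item[(ii)] Suppose also that $\dv b(t,\cdot)\ge-c(t)$ with $0\le c\in L^1(0,T)$. Let $X^m(x)$ be the solution with drift $b*\eta_{1/m}$ started at $x$. There is a measurable field $X_t(x)$ such that
\[
\int_{|x|\le R}E\Big[1\wedge\sup_{t\le T}|X_t^m(x)-X_t(x)|\Big]dx\longrightarrow0\quad\text{for all }R .
\]
For a.e.\ $x$ the process $X(x)$ is a strong solution started at $x$, and $\int P(X_t(x)\in D)\,dx\le e^{\|c\|_1}|D|$ for all Borel sets $D$. If $X_0$ is independent of $L$ and has a bounded density, then $X(X_0)$ is the unique solution with bounded densities.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{1.} \emph{Uniqueness.} Write $\nabla b=Y_1+Y_2+Y_3$ according to \eqref{class}, and put $V=-(1-\cS)^{-1}Y_3$. Then $\nabla b=(Y_1+Y_2-V)+\cS V$. By Plancherel's theorem, $V$ and $G=\Gamma(V)^{1/2}$ belong to $L^2(L^2)$. Take $H=|Y_1|+|Y_2|+|V|$.

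Let $X$ have bounded densities. Then (E1) holds, and (E2) follows from the maximal inequalities in $L^r$ and $L^2$. For (E3) we use equi-integrability, as in \cite{Jabin}. Given $\delta>0$, write $H=H'+H''$ with nonnegative $H'\in L^1(L^\infty)+L^2(L^2)$ and $\|H''\|_{L^1(L^1)}\le\delta$. Then $E\int_0^TMH'(t,X_t)dt<\infty$. Moreover
\[
\widetilde M_\eps H''(t,x)\le C\|H''(t,\cdot)\|_1+C\sum_{i\ge0}\min\{1,(2^{-i}/\eps)^{1/2}\}\,[H''(t,\cdot)]_{x,2^{-i}},
\]
so that $E\int_0^T\widetilde M_\eps H''(t,X_t)dt\le C\delta(1+\log(1/\eps))$, with $C$ independent of $\delta$ and $\eps$. This gives (E3), and Theorem \ref{Main} proves (i).

\textbf{2.} \emph{Existence.} The map $x\mapsto X^m_t(x)$ is a diffeomorphism with Jacobian at least $e^{-\|c\|_1}$. Let $X_0$ be a standard Gaussian vector independent of $L$. Then the processes $X^m(X_0)$ have uniformly bounded densities. Their drifts are uniformly integrable: the mollifications of the $L^1(L^r)$ part of $b$ converge in that space, and those of the other part are bounded by an integrable function of $t$.

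We now argue as in \cite{GK}. Apply Lemma \ref{Compact} to any two subsequences of $X^m(X_0)$. By (i), the two limit solutions coincide. Hence $X^m(X_0)$ is a Cauchy sequence in probability, uniformly in $t$, and its limit is a solution. Fubini's theorem gives the field $X(x)$, and the bound $\int P(X^m_t(x)\in D)dx\le e^{\|c\|_1}|D|$ passes to the limit. The last assertion follows from this bound and (i).
\end{proof}

\begin{corollary}\label{Sobolev}
Let $\alpha\in(0,2)$ and $\operatorname{Re}\Psi(\xi)\ge c|\xi|^\alpha$ for some $c>0$ and large $|\xi|$. Then Theorem \ref{Flow} applies to every
\[
b\in L^p\big(0,T;W^{s,p}(\R^d)\big),\qquad1<p\le2,\quad s=1-\alpha+\frac\alpha p .
\]
\end{corollary}

\begin{proof}
Let $Y_k=\Delta_k\nabla b$ and $a_k=2^{-k\alpha(p-1)}\|Y_k\|_{L^p(L^p)}^p$, so that $\sum_ka_k<\infty$. We have $\nabla b=\sum_k\widetilde\Delta_kY_k$, where the $\widetilde\Delta_k$ are slightly wider blocks. Split $Y_k=Y_k'+Y_k''$ with $Y_k'=Y_k\one_{\{|Y_k|>2^{k\alpha}\}}$. Then
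\[
\|Y_k'\|_{L^1(L^1)}\le a_k,\qquad2^{-k\alpha}\|Y_k''\|^2_{L^2(L^2)}\le a_k .
\]
Hence $\sum_k\widetilde\Delta_kY_k'\in L^1(L^1)$, and by almost orthogonality $\sum_k\widetilde\Delta_kY_k''\in L^2(H^{-\Psi})$.
\end{proof}

\subsection{Discontinuous Drifts}

Let $d\ge2$ and $\alpha\in(1,2)$, let $L$ be $\alpha$-stable, and let $b=b(x)$ be bounded and Borel. By \cite{CW} and \cite{BJ}, equation \eqref{SDE} has a solution from every point $x$, this solution is unique in law, and
\begin{equation}
P(X_t\in dy)\le C\min\big\{t^{-d/\alpha},\,t|x-y|^{-d-\alpha}\big\}\,dy,\qquad0<t\le T.\label{heat}
\end{equation}
Existence, and the bound \eqref{heat} for every solution, carry over to truncated stable noise. Indeed, conditioning on the absence of jumps larger than one gives existence. Conversely, to a solution with truncated noise we can add independent large jumps, restarting it at the first of them. This gives a solution with stable noise, which equals the given one on an independent event of positive probability. In the next theorem uniqueness therefore holds among \emph{all} solutions.

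\begin{theorem}\label{Jump}
Let $d\ge2$ and $\alpha\in(1,2)$, let $L$ be $\alpha$-stable or truncated $\alpha$-stable, and let $b:\R^d\to\R^d$ be bounded and Borel.
\begin{enumerate}
\item[(i)] Let $\Sigma$ be a finite union of rotated graphs of Lipschitz functions on $\R^{d-1}$, and let $\delta(x)=\operatorname{dist}(x,\Sigma)$. Suppose that for some $\beta\in(1-\alpha/2,1]$ we have $|b(x)-b(y)|\le C|x-y|^\beta$ whenever $|x-y|\le\delta(x)/2$. Then \eqref{SDE} has a pathwise unique strong solution from every point.
\item[(ii)] If $b\in H^{1-\alpha/2}(\R^d)$, in particular if $b\in BV(\R^d)$, the same holds for all starting points outside a set of Hausdorff dimension at most $d-\alpha$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{Main} it suffices to show that every solution has finite energy. Condition (E1) follows from \eqref{heat}. Put $s=1-\alpha/2$.

(i) We have $\cS+\mathcal R=-c(-\Delta)^{\alpha/2}$, where $\mathcal R$ collects the jumps larger than one and is bounded on $L^\infty$. For $k\ge1$ let
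\[
V_k=-c^{-1}(-\Delta)^{-\alpha/2}\nabla\Delta_kb=2^{k(1-\alpha)}u_k .
\]
Here $u_k$ is the convolution of $b$ with a fixed Schwartz kernel of mean zero, rescaled to the length $2^{-k}$. Hence
\[
|u_k(x)|+2^{-k}|\nabla u_k(x)|\le C\big(2^{-k\beta}+(1+2^k\delta(x))^{-1}\big).
\]
In particular $V=\sum_{k\ge1}V_k$ is bounded, and $\nabla b=A+\cS V$ with the bounded field $A=\nabla\Delta_0b+\mathcal RV$. We always have $\Gamma(u_k)\le C2^{k\alpha}$. If $2^k\delta(x)>2$, we split the integral \eqref{Gamma} at $|y|=\delta(x)/2$; the outer part is at most $C\delta(x)^{-\alpha}$. Altogether
\[
\Gamma(V_k)^{1/2}\le C2^{ks}\big(2^{-k\beta}+(1+2^k\delta)^{-\alpha/2}\big).
\]
Since $\beta>s$ and $\alpha/2>s$, summation gives a gauge with constant $H$ and $G=C(1+\delta^{-s})$.

For $0<a<1$, integration transversally to each graph shows that $[\delta^{-a}]_{x,r}\le Cr^{-a}$ for all $x$ and $r$. With $a=s$ this yields $MG\le C(1+\delta^{-s})$. With $a=2s=2-\alpha$ and \eqref{heat} it yields $E\,\delta(X_t)^{-2s}\le Ct^{-(2-\alpha)/\alpha}$. This is integrable at $t=0$ because $\alpha>1$.

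(ii) Recall that $BV\cap L^\infty\subset H^s$ for $s<\frac12$. As in the proof of Theorem \ref{Flow} there is a gauge with $H,G\in L^2(\R^d)$. Then $F=(MH)^2+(MG)^2$ is integrable, and \eqref{heat} gives
\[
E\int_0^TF(X_t)\,dt\le C\int F(y)\,|x-y|^{\alpha-d}dy .
\]
The right hand side is integrable in $x$ with respect to any finite measure $m$ satisfying $m(B(z,r))\le r^\gamma$ for some $\gamma>d-\alpha$ and all $z,r$. By Frostman's lemma it is finite outside a set of dimension at most $d-\alpha$.
\end{proof}

\begin{remark}\label{Holder}
If $b(t,\cdot)\in C_b^\beta(\R^d)$ with $\beta>1-\alpha/2$, the construction of the gauge in (i) works for all $\alpha\in(0,2)$, without the terms involving $\delta$. It gives $H+G\le C\|b(t,\cdot)\|_{C^\beta_b}$. For stable and truncated stable noise, Corollary \ref{Bounded} thus contains the existence and uniqueness statements of \cite{Priola,HP,CSZ}.
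\end{remark}

\subsection{Sharpness}

Below the line $s=1-\alpha+\alpha/p$, Tian and Wei \cite{TW} showed that uniqueness can fail from a particular starting point. To see that Corollary \ref{Sobolev} is optimal we need a divergence free example with bounded densities. We use a cascade of scales, as in \cite{Depauw}, built from alternating shears, as in \cite{HR}.

\begin{theorem}\label{Sharp}
Let $d\ge2$ and $\alpha\in(0,2)$, and let $L$ be $\alpha$-stable or truncated $\alpha$-stable. Let $1<p\le2$ and $0<s<1-\alpha+\alpha/p$. There is a compactly supported divergence free drift $b\in L^p(0,T;C_b^s(\R^d))$ for which \eqref{SDE} has two solutions with bounded densities, with the same $L$ and $X_0$, and with $P(X_T\ne X_T')\ge\frac12$.
\end{theorem}

\begin{proof}
\textbf{1.} \emph{The drift.} Choose $\alpha'>\alpha$ with $(1-s)p>\alpha'(p-1)$. Put
\[
a_k=(k!)^{-2},\qquad\tau_k=a_k^{\alpha'},\qquad t_k=\sum_{n\ge k}\tau_n,
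\]
and let $i(k)\in\{1,2\}$ have the parity of $k$. Let $k_0$ be large, so that in particular $t_{k_0}\le T$. For $k\ge k_0$ choose a smooth function $\phi_k:\R\to[-1,1]$ with $\phi_k(u+1)=-\phi_k(u)$, $\phi_k=1$ on $[k^{-2},1-k^{-2}]$ and $|\phi_k'|\le Ck^2$. Let $\chi\in C_c^\infty(\R^d)$ be equal to one on $B(0,5)$. On the time interval $[t_{k+1},t_k)$, which we call stage $k$, define
\[
b=\partial_{i(k)}\Xi_k\;\mathbf e_{i(k-1)}-\partial_{i(k-1)}\Xi_k\;\mathbf e_{i(k)},\qquad\Xi_k(x)=\frac{a_{k-1}a_k}{2\tau_k}\,\chi(x)\int_0^{x_{i(k)}/a_k}\phi_k(u)\,du .
\]
At all other times let $b=0$. Then $\dv b=0$, and in $B(0,5)$ the drift of stage $k$ is the shear $\frac{a_{k-1}}{2\tau_k}\phi_k(x_{i(k)}/a_k)\,\mathbf e_{i(k-1)}$. In this stage $\|b\|_\infty\le Ca_{k-1}/\tau_k$ and $\|b\|_{C_b^s}\le Ck^4a_k^{1-s}/\tau_k$. So $b\in L^p(C_b^s)$ by the choice of $\alpha'$, and $\|b\|_{L^1(L^\infty)}\le1$ for large $k_0$.

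\textbf{2.} \emph{Separation.} Let $X_0$ be uniform on the unit ball and let $m>k_0$. Let $X^m,X'^m$ be the solutions with the Lipschitz drift $b\one_{\{t\ge t_{m+1}\}}$, started at $X_0$ and $X_0+a_m\mathbf e_{i(m)}$. Their densities are bounded by that of $X_0$. Consider the event on which $\sup_{t\le t_{k_0}}|L_t|\le1$ and, for $k_0\le k\le m$,
\[
\operatorname{dist}\big((X^m_{t_{k+1}})_{i(k)}/a_k,\mathbb Z\big)\ge4k^{-2},\qquad\sup_{t_{k+1}\le t\le t_k}|L_t-L_{t_{k+1}}|\le k^{-2}a_k .
\]
The first requirement keeps both solutions in $B(0,5)$ up to time $t_{k_0}$. By the density bound and the inequality $P(\sup_{t\le\tau}|L_t|>r)\le C\tau r^{-\alpha}$, the event fails with probability at most
\[
Ct_{k_0}+C\sum_{k\ge k_0}\big(k^{-2}+k^{2\alpha}a_k^{\alpha'-\alpha}\big),
\]
which is less than $\frac12$ for large $k_0$. We claim that on this event $Z=X'^m-X^m$ satisfies, at time $t_{k+1}$,
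\begin{equation}
\big||Z_{i(k)}|-a_k\big|\le2a_{k+2},\qquad|Z_{i(k-1)}|\le2a_{k+1},\qquad k_0-1\le k\le m.\label{ind}
\end{equation}
This is true for $k=m$. Suppose it holds for some $k\ge k_0$. During stage $k$ the coordinate $i(k)$ of both solutions is moved only by the noise, so $Z_{i(k)}$ is constant. Since $2a_{k+2}/a_k\le2k^{-2}$, the function $\phi_k$ takes constant and opposite values $\pm1$ along the two solutions. Hence $Z_{i(k-1)}$ changes by $\pm a_{k-1}$, which gives \eqref{ind} for $k-1$.

It follows that $P(|Z_T|\ge a_{k_0-1}/2)\ge\frac12$ for all $m$. This inequality passes to the pair of solutions provided by Lemma \ref{Compact}.
\end{proof}

\begin{remark}
The square in (E2) cannot be replaced by any power $p<2$. Indeed, for $1<p<2$ we may take $s>1-\alpha/2$ in Theorem \ref{Sharp}, and Remark \ref{Holder} then gives a gauge with $H,G\in L^p(L^\infty)$. Nor can the integral in (E2) be allowed to diverge logarithmically. The Brownian equation without a strong solution in \cite{LZ} has the drift $t^{-1/2}b_0(x/\sqrt t)$ with $b_0\in C_c^\infty$, and $V=2\nabla\Delta^{-1}b$ gives the gauge $H=0$, $G=Ct^{-1/2}$.
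\end{remark}

\end{document}
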